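# Indecomposable $K_1$ and regulators of arbitrary K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every non-isotrivial one-parameter family of projective K3 surfaces, the transcendental regulator on $CH^2(X,1)$ has image of infinite rank for all but countably many members. For every projective K3 surface over $\mathbb C$ or $\overline{\mathbb Q}$, the indecomposable part of $CH^2(X,1)$ has infinite rank and the image of the real regulator spans $H^{1,1}(X,\mathbb R)$. We also prove a non-archimedean analogue of the last statement.

## 1. Introduction

Let $X$ be a smooth projective surface over an algebraically closed field $k$. Higher Chow groups are taken with rational coefficients. A class in $CH^2(X,1)$ is represented by a sum $\xi=\sum (C_j,f_j)$, where $f_j$ is a nonzero rational function on a curve $C_j$ and $\sum\operatorname{div}f_j=0$. Classes with all $f_j$ constant are *decomposable*. Put
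$$I(X)=CH^2(X,1)/\{\text{decomposable classes}\}.$$

For a complex K3 surface there are two regulators. The *real regulator* $r(\xi)\in H^{1,1}(X,\mathbb R)^\vee$ sends a closed real $(1,1)$-form $\eta$ to
$$\langle\xi,\eta\rangle=\sum_j\int_{C_j}\log|f_j|\,\eta .$$
The *transcendental regulator* is
$$\Phi:I(X)\to H^{2,0}(X)^\vee/H_2(X,\mathbb Q),\qquad \Phi(\xi)(\omega)=\int_\Gamma\omega,\quad \partial\Gamma=\sum_j f_j^{-1}[0,\infty].$$

### Previous results

Del Angel and Müller-Stach [AM] studied one cycle on the mirror quartics $xyz(x+y+z+bw)+w^4=0$. Their main theorem asserts that its transcendental regulator is nonzero for all but countably many $b$. Chen, Doran, Kerr and Lewis [CDKL, §1] later pointed out that this particular cycle is 2-torsion. Nothing below depends on [AM]. The best results I know of are the following.

* **Transcendental regulator.** By [CDKL, Theorem 1.1], $\Phi\ne0$ for a very general member of a general $(20-\ell)$-dimensional family of generic Picard number $\ell<20$. Sato [Sa] obtained rank at least 18 for very general Kummer surfaces of product type. Further families are treated in [MS].
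* **Real regulator.** Chen and Lewis [CL] proved that $r\otimes\mathbb R$ is surjective (the Hodge-$\mathcal D$-conjecture) for K3 and abelian surfaces outside a proper real-analytic subset of moduli.
* **Infinite rank and boundary maps.** Collino [Co] proved infinite generation for general quartics. Cycles with nontrivial boundary in the localization sequence are known for products of elliptic curves [Mi, Sp, Sr3], abelian surfaces [Sr1] and K3 surfaces of degree two [Sr2].

These results concern general members of families, or surfaces of special type.

### New results

**Theorem A.** *Let $\mathcal X\to S$ be a smooth projective family of K3 surfaces over a smooth connected complex algebraic curve. Assume that the fibres are not all isomorphic. Then for all but countably many $s\in S$, the image of $\Phi$ on $I(X_s)$ has infinite dimension over $\mathbb Q$.*

**Theorem B.** *For every projective K3 surface $X$ over $\mathbb C$ or over $\overline{\mathbb Q}$, we have $\dim_{\mathbb Q}I(X)=\infty$.*

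**Theorem C.** *Let $X$ be any projective K3 surface over an algebraically closed subfield $k\subset\mathbb C$. Then*
$$r\otimes\mathbb R:CH^2(X,1)\otimes\mathbb R\to H^{1,1}(X_{\mathbb C},\mathbb R)^\vee$$
*is surjective.*

**Theorem D.** *Let $S$ be a smooth connected complex algebraic curve, or a nonempty open subscheme of the spectrum of the ring of integers of a number field. Let $K$ be its function field and $\mathcal X\to S$ a smooth projective family of K3 surfaces. There is a finite set $\Sigma$ of closed points of $S$ with the following property. If $v$ is a place of $\overline K$ above a closed point of $S\setminus\Sigma$ and the geometric fibre $X_v$ is not uniruled, then the boundary map*
$$\partial_v:CH^2(\mathcal X_{\overline K},1)\to NS(X_v)_{\mathbb Q}$$
*is surjective.*

The condition on $X_v$ holds automatically unless $X_v$ is supersingular. Theorems B and C also hold for all abelian surfaces (see the end of §7).

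For the mirror quartics, Theorem A gives infinitely many independent values of $\Phi$ for all but countably many $b$. Theorem B gives infinitely many independent indecomposable classes on every K3 surface in the family.

I do not prove that $\Phi\neq0$ on every individual K3 surface. Theorem C concerns one embedding of $k$, not all embeddings of a number field at once. The case of Picard number 20 in Theorem B uses Spiess's construction [Sp], and I claim no novelty for that case.

The main construction uses torsion points on a family of genus one curves covering $X$. It is suggested by the use of torsion multisections as constant cycle curves by Huybrechts and Voisin [H].

## 2. Conventions and quoted results

We allow pairs $(C,f)$ in which $C$ is a smooth projective curve with a nonconstant map $\nu:C\to X$. Such a pair stands for the curve $\nu(C)$ with the norm of $f$, and its divisor is $\nu_*\operatorname{div}f$. A *precycle* is a rational combination of pairs, with no condition on its divisor. The formula for $\langle\xi,\eta\rangle$ makes sense for precycles. We normalize $dd^c$ by $dd^c\log|f|=[\operatorname{div}f]$. Density refers to the complex topology unless stated otherwise.

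We use the following published results.

**(R1)** (Bogomolov–Mumford [MM]; see [LL] for arbitrary characteristic.) The Picard group of a projective K3 surface over an algebraically closed field is generated by integral rational curves.

**(R2)** (Chen–Gounelas [CG, Theorem A].) Let $X$ be a projective K3 surface over an algebraically closed field of characteristic zero. There is a smooth family $\mathcal E\to T$ of genus one curves with nonconstant moduli over an irreducible curve, and a morphism $\mathcal E\to X$, such that one fibre is the normalization of an integral curve $C\subset X$ with $C^2>0$.

**(R3)** (Chen–Gounelas–Liedtke [CGL, Theorem B].) Consider a smooth projective family of K3 surfaces over a discrete valuation ring with algebraically closed residue field, whose special fibre is not uniruled. Every integral rational curve on the special fibre is a component of the specialization of an integral rational curve on the geometric generic fibre. (Their hypothesis that the curve deform in the expected dimension holds, since rational curves on a non-uniruled surface do not move.)

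**(R4)** (DeMarco–Mavraki [DM, Corollary 1.2 and §3.3].) Let $P$ be a section of nonzero canonical height of an elliptic surface over a smooth projective curve $\overline C$, all defined over a number field $K\subset\mathbb C$. There is a probability measure $\mu$ on $\overline C(\mathbb C)$, without atoms, with the following property. For any sequence of distinct $t_n\in\overline C(\overline K)$ with $P(t_n)$ torsion, the Galois orbits of the $t_n$ equidistribute to $\mu$. The height condition holds if $P$ is non-torsion and the $j$-invariant is nonconstant.

**(R5)** (Green, Oguiso [O].) In a family as in Theorem A, the points where the Picard number exceeds that of the geometric generic fibre are dense.

## 3. Triangle cycles

### 3.1. A covering family

**Lemma 3.1.** *Let $X$ be a projective K3 surface over an algebraically closed field $k$ of characteristic zero. There exist an elliptic scheme $\pi:Y\to B$ over a smooth connected curve, with zero section $e$, and an étale morphism $F:Y\to X$, such that:*

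1. *the $j$-invariant is nonconstant;*
2. *$(F_*Y_t)^2>0$ for $t\in B$;*
3. *$F\circ e=\kappa\circ b$ for some nonconstant morphisms $b:B\to\mathbb A^1\subset\mathbb P^1$ and $\kappa:\mathbb P^1\to X$.*

*Proof.* Take the family (R2), with $T$ normalized. The map $\mathcal E\to X$ is dominant, since otherwise all fibres would map birationally onto $C$ and would be isomorphic. So the 2-form of $X$ pulls back to a nonzero 2-form on $\mathcal E$. Its zero divisor has degree zero on the fibres by adjunction, and is therefore vertical. After shrinking $T$, the map $\mathcal E\to X$ is étale.

By (R1), some rational curve $R\subset X$ has $R\cdot C\ne0$. Its preimage in $\mathcal E$ meets every fibre, so it has a component dominating $T$. Let $B$ be a sufficiently small open subset of this component, étale over $T$. Take $Y=\mathcal E\times_TB$ with its tautological section, and let $\kappa$ be the normalization of $R$. ∎

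By (2), any two curves $F(Y_t)$ and $F(Y_{t'})$ meet. Hence the smooth surface $Y\times_XY$ surjects onto $B\times B$. Fix a connected component
$$Z\subset Y\times_XY\quad\text{dominating } B\times B.$$
The projections $p_1,p_2:Z\to Y$ are étale, and $Fp_1=Fp_2$.

Let $y\in Y_t$ be a torsion point, with $ny=0$. Choose $f_y$ on $Y_t$ with divisor $n(y)-n(e(t))$. With $\zeta$ the coordinate on $\mathbb P^1$, define the precycle
$$\Theta(y)=\tfrac1n(Y_t,f_y)+(\mathbb P^1,\zeta-b(t)),$$
where the two curves map to $X$ by $F$ and $\kappa$. It is well defined modulo decomposable cycles, and
$$\operatorname{div}\Theta(y)=F(y)-\kappa(\infty).\tag{1}$$

Call $w\in Z(k)$ *doubly torsion* if $p_1(w)$ and $p_2(w)$ are both torsion. For such $w$, (1) shows that
$$\xi_w=\Theta(p_1w)-\Theta(p_2w)$$
is a cycle. It is supported on two curves of the family and one rational curve. Its class in $I(X)$ depends only on $w$.

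### 3.2. Betti coordinates

We recall some standard facts (see [CMZ] for Betti coordinates). Over a small disc with coordinate $t$, a complex elliptic scheme has fibres $\mathbb C/(\mathbb Z+\mathbb Z\tau(t))$. Write the fibre coordinate as
$$z=\alpha+\beta\tau(t),\qquad\alpha,\beta\in\mathbb R.$$
The local holomorphic sections on which $(\alpha,\beta)$ is constant form the *Betti foliation*. Its tangent spaces are the kernels of the $(1,0)$-form
$$\theta=d\alpha+\tau\,d\beta=dz-\beta\tau'(t)\,dt .$$
Torsion points are the points with $\alpha,\beta\in\mathbb Q$.

Suppose the base is a connected algebraic curve and $j$ is nonconstant. Then the monodromy has finite index in $SL_2(\mathbb Z)$. For some $N>0$ it therefore contains the maps $(\alpha,\beta)\mapsto(\alpha+N\beta,\beta)$ and $(\alpha,\beta)\mapsto(\alpha,\beta+N\alpha)$. This has two consequences.

* A point of a fibre fixed by the monodromy is torsion.
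* A point with $\beta\notin\mathbb Q$ has dense orbit in its fibre, so its leaf is dense in the total space.

**Lemma 3.2.** *Let $P$ be a section of an elliptic scheme with nonconstant $j$ over a smooth connected complex algebraic curve. The points $t$ for which $P(t)$ is torsion are dense.*

*Proof.* Near a point $t_0$, lift $P$ to a holomorphic function $z(t)$ and write $z(t_0)=\alpha_0+\beta_0\tau(t_0)$. If $z-\alpha_0-\beta_0\tau$ vanishes identically, then by analytic continuation $P$ is a leaf. In that case $P(t_0)$ is fixed by the monodromy, hence torsion. Otherwise, by Hurwitz's theorem, $z-\alpha-\beta\tau$ has a zero near $t_0$ for every rational $(\alpha,\beta)$ close enough to $(\alpha_0,\beta_0)$. ∎

**Lemma 3.3.** *If $k\subset\mathbb C$, the doubly torsion points of $Z(k)$ are dense in $Z(\mathbb C)$.*

*Proof.* Since $p_1$ is open, the union of the smooth curves $p_1^{-1}(Y[n])$ is dense. Let $C$ be a component of one of them. If $\pi p_2$ is nonconstant on $C$, apply Lemma 3.2 to the section $p_2|_C$ of the pulled-back elliptic scheme. Otherwise $p_2$ maps $C$ openly into one fibre. In both cases the doubly torsion points are dense in $C(\mathbb C)$.

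Finally, the doubly torsion locus is a union of closed $k$-subvarieties. The $k$-points are dense in each of them, because $k$ is algebraically closed. ∎

## 4. The real regulator

Let $k\subset\mathbb C$. Let $\eta$ be a smooth closed real $(1,1)$-form on $X(\mathbb C)$ whose class is orthogonal to $NS(X)$.

The form $\eta$ has integral zero on every curve. So there is a smooth real function $g$ on $\mathbb P^1$ with $dd^cg=\kappa^*\eta$ and $g(\infty)=0$. For the same reason there is a unique function $u:Y(\mathbb C)\to\mathbb R$ with
$$dd^c(u|_{Y_t})=F^*\eta|_{Y_t},\qquad u(e(t))=g(b(t))\qquad(t\in B).$$
Solving this equation by Fourier series in $(\alpha,\beta)$ shows that $u$ is smooth on $Y$.

By the Poincaré–Lelong formula, for a torsion point $y\in Y_t$,
$$\langle\Theta(y),\eta\rangle=\big(u(y)-u(e(t))\big)+\big(g(b(t))-g(\infty)\big)=u(y).$$
Put $W=u\circ p_1-u\circ p_2$, a smooth function on $Z(\mathbb C)$. Then
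$$\langle\xi_w,\eta\rangle=W(w)\quad\text{for every doubly torsion }w.\tag{2}$$

**Proposition 4.1.** *If $[\eta]\neq0$, then $W$ is not constant.*

*Proof.* Put $\eta'=F^*\eta-dd^cu$. This is a closed real $(1,1)$-form on $Y$ which restricts to zero on the fibres.

*Step 1: $\eta'$ restricts to zero on torsion sections.* Let $s$ be an $n$-torsion section over a disc $\Delta\subset B$. There is a meromorphic function $f$ on $\pi^{-1}(\Delta)$ with divisor $n\,s(\Delta)-n\,e(\Delta)$. Fibre by fibre we have
$$\pi_*(\log|f|\,F^*\eta)=n(u\circ s-u\circ e).$$
Apply $dd^c$ in the sense of currents. As $\pi$ is proper and $\eta$ is closed of type $(1,1)$, Poincaré–Lelong gives
$$s^*F^*\eta-e^*F^*\eta=dd^c(u\circ s)-dd^c(u\circ e).$$
Also $dd^c(u\circ e)=b^*\kappa^*\eta=e^*F^*\eta$. Hence $s^*\eta'=0$.

*Step 2: the shape of $\eta'$.* Over $\Delta$, expand $\eta'$ in the coframe $\theta,dt$. The coefficient of $\theta\wedge\bar\theta$ vanishes, because $\eta'$ is zero on the fibres. The coefficient of $dt\wedge d\bar t$ vanishes at torsion points by Step 1, hence everywhere. So
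$$\eta'=\phi\,\theta\wedge d\bar t+\bar\phi\,\bar\theta\wedge dt$$
for a smooth function $\phi$ on $\pi^{-1}(\Delta)$.

The coefficient of $d\alpha\wedge d\beta\wedge d\bar t$ in $d\eta'=0$ gives $\partial_\beta\phi=\tau\,\partial_\alpha\phi$. This is the Cauchy–Riemann equation on the compact fibre. Thus $\phi=\phi(t)$ depends only on $t$.

For a $(1,0)$-vector $v=\partial_t+h\,\partial_z$, written in the coordinates $(t,z)$, we obtain
$$\eta'(v,\bar v)=2i\,\operatorname{Im}\big(\phi\,(h-\beta\tau')\big).\tag{3}$$
This is a real-affine function of $h$.

*Step 3: if $W$ is constant, then $\eta'=0$.* Since $Fp_1=Fp_2$, the equation $dd^cW=0$ says that $p_1^*\eta'=p_2^*\eta'$. Therefore $p_1^*\eta'$ restricts to zero on the fibres of $\pi p_2$.

Choose a nonempty Zariski open $Y'\subset Y$ such that $p_1^{-1}(Y')\to Y'$ is finite and $(\pi p_1,\pi p_2)$ is étale on $p_1^{-1}(Y')$. Let $y\in Y'$ lie over $\Delta$. At each $w\in p_1^{-1}(y)$ there is a unique $(1,0)$-vector $v_w$ which is killed by $d(\pi p_2)$ and is sent to $\partial_t$ by $d(\pi p_1)$.

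Average the vectors $dp_1(v_w)$ over $w\in p_1^{-1}(y)$. This gives a holomorphic vector field $\partial_t+h(t,z)\partial_z$ on $Y'\cap\pi^{-1}(\Delta)$. The expression (3) vanishes on each $dp_1(v_w)$. Being affine in $h$, it vanishes on their average:
$$\operatorname{Im}\big(\phi\,(h-\beta\tau')\big)=0.\tag{4}$$

Fix $t$ with $\tau'(t)\ne0$ and $Y_t\cap Y'\neq\emptyset$. Then $h(z)=h(t,z)$ is holomorphic outside a discrete subset of $\mathbb C$. Invariance of the vector field under the deck transformations gives
$$h(z+1)=h(z),\qquad h(z+\tau)=h(z)+\tau'.\tag{5}$$
Put $c=\operatorname{Im}(\phi\tau')/\operatorname{Im}\tau\in\mathbb R$. Since $\beta=\operatorname{Im}z/\operatorname{Im}\tau$, equation (4) says that the holomorphic function $\phi h(z)-cz$ is real-valued. It is therefore constant.

The first identity in (5) now gives $c=0$, and the second gives $\phi\tau'=0$. So $\phi(t)=0$. This holds for a dense set of $t$, hence $\eta'=0$.

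*Step 4: conclusion.* If $W$ is constant, then $F^*\eta=dd^cu$ is exact on $Y$. Extend $F$ to a morphism $\bar F:\overline Y\to X$ from a smooth projective compactification. The class $\bar F^*[\eta]$ vanishes on $Y$, so it is a real combination of classes of curves in $\overline Y\setminus Y$. Pushing forward gives $[\eta]\in NS(X)_{\mathbb R}$. But $[\eta]$ is orthogonal to $NS(X)$, on which the intersection form is nondegenerate. So $[\eta]=0$. ∎

**Proof of Theorem C.** Suppose that a class $[\eta]\in H^{1,1}(X_{\mathbb C},\mathbb R)$ pairs to zero with all of $CH^2(X,1)$. Pairing with the decomposable cycles $(C,2)$ shows that $[\eta]$ is orthogonal to $NS(X)=NS(X_{\mathbb C})$. By (2) and Lemma 3.3, $W$ vanishes on a dense set, hence everywhere. Proposition 4.1 gives $[\eta]=0$. ∎

## 5. The boundary map

### 5.1. Generalities

Let $S$ and $K$ be as in Theorem D. Let $\mathcal X\to S$ be any smooth projective family of surfaces, and put $X=\mathcal X_{\overline K}$. A *place* is a valuation $v$ of $\overline K$ extending the valuation of a closed point of $S$. Its residue field is $\mathbb C$ or $\overline{\mathbb F}_p$. Let $N_v\subset NS(X_v)_{\mathbb Q}$ be the image of $NS(X)_{\mathbb Q}$ under specialization.

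Given $v$, we write $\mathcal O\subset\overline K$ for a discrete valuation ring finite over the strict henselization of $S$ at $v$. We enlarge it when necessary.

Let $(C,f)$ be a pair, with map $\nu:C\to X$. Choose a normal proper model of $C$ over $\mathcal O$ to which $\nu$ extends. Define $\partial_v(C,f)\in NS(X_v)_{\mathbb Q}$ as the push-forward of the vertical part of $\operatorname{div}f$, divided by the ramification index of $\mathcal O$ over $S$. On cycles, this is the boundary map of the localization sequence. The following properties are immediate.

* If the model can be chosen smooth, then $\partial_v(C,f)\in N_v$.
* The decomposable classes map onto $N_v$. So $\partial_v$ induces a map $\bar\partial_v:I(X)\to NS(X_v)_{\mathbb Q}/N_v$.
* A given cycle has zero boundary at all places except those above finitely many points of $S$.

The last property and induction give the following lemma.

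**Lemma 5.1.** *Suppose that infinitely many closed points of $S$ lie below a place $v$ with $\bar\partial_v\ne0$. Then there are cycles $\xi_1,\xi_2,\dots$ and places $v_1,v_2,\dots$ such that $\bar\partial_{v_i}\xi_i\ne0$, and $\partial_{v_j}\xi_i=0$ for $j>i$. In particular, every nontrivial rational combination of the $\xi_i$ has nonzero image under some $\bar\partial_{v_j}$.* ∎

### 5.2. Proof of Theorem D

*Step 0: choice of $\Sigma$.* Apply Lemma 3.1 over $\overline K$. Choose smooth projective compactifications with morphisms $\bar\pi:\overline Y\to\overline B$ and $\bar F:\overline Y\to X$, such that $Y=\bar\pi^{-1}(B)$.

All these data are defined over a finite extension of $K$. Spreading them out, we find a finite set $\Sigma$ such that at every place not above $\Sigma$ they extend over $\mathcal O$ with these properties:

* $\overline{\mathcal Y}$ and $\overline{\mathcal B}$ are smooth and projective with connected fibres, and $\bar\pi,\bar F,\kappa,b$ extend.
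* $\mathcal Y=\bar\pi^{-1}(\mathcal B)\to\mathcal B$ is an elliptic scheme, $B_v$ is nonempty, and $j$ is nonconstant on $B_v$.
* $F:\mathcal Y\to\mathcal X_{\mathcal O}$ is étale.
* Each component of $\overline{\mathcal Y}\setminus\mathcal Y$ is flat over $\mathcal O$ and has irreducible special fibre.

Fix such a place $v$, with $X_v$ not uniruled. Let $0\ne D\in NS(X_v)_{\mathbb Q}$ be orthogonal to $N_v$. The image of $\partial_v$ contains $N_v$, and the intersection form is nondegenerate. So it suffices to find, for each such $D$, a cycle $\xi$ with $D\cdot\partial_v\xi\ne0$.

*Step 1: curves on which $D$ has nonzero degree.* Every irreducible curve contained in a fibre of $\overline Y_v\to\overline B_v$ is, up to a multiple, the specialization of a curve on $\overline Y$. The same holds for the closure of the zero section. Hence $\bar F^*D$ is orthogonal to all these curves.

Let $T\subset Y_v[n]$ be an integral curve, of degree $d$ over $B_v$. The divisor $n(T-d\,e)$ is principal on the generic fibre of $Y_v\to B_v$. Therefore $\bar F^*D$ is also orthogonal to the closure of $T$.

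Since $\bar F$ is surjective on special fibres, the projection formula gives:

> $(*)$ If $\Gamma\subset X_v$ is an integral curve with $D\cdot\Gamma\ne0$, then $F^{-1}(\Gamma)\subset Y_v$ is nonempty. None of its components lies in a fibre of $\pi$ or in any $Y_v[n]$.

*Step 2: a rational curve that breaks.* By (R1), some rational curve $\Gamma\subset X_v$ has $D\cdot\Gamma\ne0$. By (R3), it is a component of the specialization of a rational curve $\nu:\mathbb P^1\to X$.

By semistable reduction for maps, $\nu$ extends to a regular proper model $\mathcal R$ over $\mathcal O$, with reduced special fibre $\sum R_i$. Put $d_i=D\cdot\nu_*R_i$. The $d_i$ are not all zero, and $\sum d_i=0$ because $D\perp N_v$.

The intersection form on vertical divisors is negative semidefinite, with kernel spanned by the whole fibre. So there is a vertical $\mathbb Q$-divisor $V=\sum a_iR_i$ with
$$V\cdot R_i=D\cdot\nu_*R_i\quad\text{for all }i,\tag{6}$$
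and $\sum a_id_i=V^2<0$. Since $\sum d_i=0$, the coefficients $a_i$ with $d_i\ne0$ cannot all be equal. Choose components $R_+$ and $R_-$ with
$$d_+\ne0,\qquad d_-\ne0,\qquad a_+\ne a_-.$$

*Step 3: lifting torsion points.* The scheme $\mathcal Q=\mathcal R\times_{\mathcal X_{\mathcal O}}\mathcal Y$ is étale over $\mathcal R$, hence regular. By $(*)$, its special fibre has a component $Q$ above $R_+$. Again by $(*)$, the map $Q\to B_v$ is nonconstant, and $Q$ does not map into any $Y_v[n]$.

Infinitely many points of $Q$ map to torsion points. Over $\mathbb C$ this is Lemma 3.2, and over $\overline{\mathbb F}_p$ it is true of every closed point. Choose such a point $q$ lying above a point of $R_+$ that is on no other $R_i$. Say $q$ maps into $Y_v[n]$.

Near $q$, the preimage of the Cartier divisor $\mathcal Y[n]$ is defined by one equation. This equation vanishes at $q$ but not along $Q$, which is the only vertical component through $q$. So the preimage has a horizontal component through $q$.

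After enlarging $\mathcal O$, this gives a section $x_+$ of $\mathcal R$ and a torsion point $y_+\in\mathcal Y(\mathcal O)$ with $\nu(x_+)=F(y_+)$. The section $x_+$ meets no component of the special fibre other than $R_+$. Construct $x_-$ and $y_-$ from $R_-$ in the same way.

When enlarging $\mathcal O$, we replace $\mathcal R$ by the minimal resolution of its base change and $V$ by its pullback. This preserves (6) and multiplies $a_+$ and $a_-$ by the same positive integer.

*Step 4: the cycle.* Choose $f$ on $\mathbb P^1$ with divisor $x_+-x_-$. By (1),
$$\xi=(\mathbb P^1\xrightarrow{\nu}X,\ f)-\Theta(y_+)+\Theta(y_-)$$
is a cycle. The curves occurring in $\Theta(y_\pm)$ have smooth proper models mapping to $\mathcal X$. So $\partial_v\Theta(y_\pm)\in N_v$, and these terms are orthogonal to $D$.

Write $\operatorname{div}_{\mathcal R}f=x_+-x_-+V_f$ with $V_f$ vertical. By (6) and $V\cdot\operatorname{div}_{\mathcal R}f=0$,
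$$D\cdot\nu_*V_f=V\cdot V_f=-V\cdot(x_+-x_-)=a_--a_+\ne0 .$$
Hence $D\cdot\partial_v\xi\ne0$. ∎

## 6. The transcendental regulator

Let $\mathcal X\to S$ be as in Theorem A, with $K=\mathbb C(S)$ and $X=\mathcal X_{\overline K}$. The next lemma is the usual principle that a normal function with a singularity is nonzero.

**Lemma 6.1.** *Let $S'$ be the normalization of $S$ in a finite extension of $K$, and let $U\subset S'$ be a nonempty Zariski open set. Let $\xi\in CH^2(\mathcal X_U,1)$ satisfy $\bar\partial_v\xi\ne0$ for some place $v$. Then $\Phi(\xi_t)\ne0$ for all but countably many $t\in U$.*

*Proof.* We work in the analytic topology and omit Tate twists. Let $p:\mathcal X_{S'}\to S'$ be the projection and put $\mathbb H=R^2p_*\mathbb Q$.

The kernel $\mathbb N$ of the sheaf map $\mathbb H\to R^2p_*\mathcal O_{\mathcal X}$ is the local system of classes that remain of type $(1,1)$. Its rank is the Picard number of a very general fibre, which equals that of $X$. So its stalk at the centre $s'\in S'$ of $v$ is $N_v$. Define $\mathcal J$ by the exact sequence
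$$0\to\mathbb H/\mathbb N\to R^2p_*\mathcal O_{\mathcal X}\to\mathcal J\to0 .$$

The Deligne complex $[\mathbb Q\to\mathcal O_{\mathcal X}\to\Omega^1_{\mathcal X}]$ maps to $[\mathbb Q\to\mathcal O_{\mathcal X}]$. Thus the Deligne class of $\xi$ gives a class in $H^2(\mathcal X_U,\mathcal O_{\mathcal X}/\mathbb Q)$. Since $R^3p_*\mathbb Q=0$, this gives a section $\psi$ of $\mathcal J$ over $U$. By the formula for the regulator [KLM], the value of $\psi$ at $t$ is $\Phi(\xi_t)$, up to sign.

The coboundary of $\psi$ in $H^1(U,\mathbb H/\mathbb N)$ is, up to sign, the image of the Betti class
$$\operatorname{cl}(\xi)\in H^3(\mathcal X_U,\mathbb Q)=H^1(U,\mathbb H).$$
Restrict to a small punctured disc $\Delta^*$ around $s'$. The residue identifies $H^1(\Delta^*,\mathbb H)$ with $H^2(X_{s'},\mathbb Q)$. Cycle classes are compatible with localization, so the residue of $\operatorname{cl}(\xi)$ is a nonzero multiple of $\partial_v\xi$. This does not lie in $N_v$. Hence $\psi\ne0$.

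By the identity theorem, the set where the germ of $\psi$ vanishes is open and closed in $U$, so it is empty. On a small disc, lift $\psi$ to a holomorphic section $\tilde\psi$ of $R^2p_*\mathcal O_{\mathcal X}$. If $\Phi(\xi_t)=0$, then $t$ is a zero of $\tilde\psi-\gamma$ for one of the countably many sections $\gamma$ of $\mathbb H$ on the disc. None of these differences vanishes identically. So there are only countably many such $t$. ∎

**Proof of Theorem A.** By (R5) and Theorem D, the hypothesis of Lemma 5.1 holds. Let $\xi_1,\xi_2,\dots$ be the resulting cycles.

Fix $m$. The cycles $\xi_1,\dots,\xi_m$ are defined over a Zariski open subset $U_m$ of a finite cover of $S$. Apply Lemma 6.1 to each of their countably many nontrivial rational combinations. It follows that $\Phi(\xi_{1,t}),\dots,\Phi(\xi_{m,t})$ are linearly independent for all but countably many $t\in U_m$.

Thus $\dim\Phi(I(X_s))\ge m$ outside a countable subset of $S$. Take the union of these subsets over all $m$. ∎

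## 7. Proof of Theorem B

If $X$ is a K3 surface over $\overline{\mathbb Q}$, the map $I(X)\to I(X_{\mathbb C})$ is injective. Indeed, $\operatorname{Pic}X=\operatorname{Pic}X_{\mathbb C}$, and a relation over $\mathbb C$ can be spread out over a smooth $\overline{\mathbb Q}$-variety and specialized to a closed point. So it suffices to treat the following three cases.

### Case 1: $X$ is complex and has no model over $\overline{\mathbb Q}$

Spread $X$ out to a smooth projective family over an irreducible affine $\overline{\mathbb Q}$-variety $T$. Then $X$ is the fibre at a point $t_1\in T(\mathbb C)$ lying over the generic point of $T$.

Let $S$ be the normalization of an irreducible curve in $T_{\mathbb C}$ through $t_1$ and a point of $T(\overline{\mathbb Q})$. The fibres over $S$ are not all isomorphic. Since the curve contains $t_1$, it meets each proper closed $\overline{\mathbb Q}$-subvariety of $T$ in a finite set.

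By Theorem A, some $s\in S$ lying over the generic point of $T$ has $\dim I(X_s)=\infty$. The surfaces $X_s$ and $X$ are conjugate under an automorphism of $\mathbb C$. Hence $I(X)\cong I(X_s)$.

### Case 2: $X$ is defined over $\overline{\mathbb Q}$ and has Picard number less than 20

Choose $\eta$ as in §4 with $[\eta]\ne0$, and use the notation of §§3–4 with $k=\overline{\mathbb Q}$.

**Lemma 7.1.** *Some curve $p_1^{-1}(Y[n])$ has a component $C$ on which both $W$ and $\pi p_2$ are nonconstant.*

*Proof.* Let $L=\ker p_1^*\theta$ be the tangent distribution of the Betti foliation pulled back by $p_1$. Suppose that $dW|_L=0$ everywhere.

Let $Y'\subset Y$ be a nonempty Zariski open set over which $p_1$ is finite. The elementary symmetric functions of the values of $W$ on the fibres of $p_1$ are continuous on $Y'$ and locally constant along Betti leaves.

Take a dense leaf, as in §3.2. It is a connected Riemann surface, in which the preimage of $Y\setminus Y'$ is discrete. Its part over $Y'$ is therefore connected, and it is dense in $Y'$. So the symmetric functions are constant. Then $W$ takes finitely many values on the connected space $Z(\mathbb C)$ and is constant. This contradicts Proposition 4.1.

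Hence $dW|_L\ne0$ on a nonempty open set. The form $d(\pi p_2)|_L$ cannot vanish identically on this set. If it did, $L=\ker d(\pi p_2)$ would be a holomorphic subbundle there. But $L$ is spanned by $\partial_t+\beta\tau'\partial_z$, and $\beta\tau'$ is not holomorphic on any open set.

So both differentials are nonzero on $L$ over some nonempty open set. The curves $p_1^{-1}(Y[n])$ are tangent to $L$ and their union is dense, so one of them meets this set. ∎

The curve $C$ is defined over $\overline{\mathbb Q}$. Pull $Y\to B$ back along $\pi p_2|_C$. This gives an elliptic scheme over $C$ with nonconstant $j$, with the section $P=p_2|_C$.

If $P$ is torsion, then every point of $C$ is doubly torsion. In that case, replace $C$ by a smooth connected curve over $\overline{\mathbb Q}$ dominating it, over which the elliptic scheme has a non-torsion section. Call that section $P$ instead.

In either case we have a morphism $\iota:C\to Z$ and a non-torsion section $P$ such that:

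* $W_C=W\circ\iota$ is nonconstant;
* $\iota(t)$ is doubly torsion for every $t$ in the set $\mathcal T=\{t:P(t)\text{ is torsion}\}$.

The set $\mathcal T$ lies in $C(\overline{\mathbb Q})$ because $P$ is non-torsion. It is dense in $C(\mathbb C)$ by Lemma 3.2.

Suppose that $I(X)$ is finite-dimensional. Choose a number field $K$ over which all our data, and cycles spanning $I(X)$, are defined. Then $\operatorname{Gal}(\overline{\mathbb Q}/K)$ acts trivially on $I(X)$. By construction, $\sigma\xi_w=\xi_{\sigma w}$ in $I(X)$. The functional $\langle\,\cdot\,,\eta\rangle$ factors through $I(X)$. So (2) gives
$$W_C(\sigma t)=W_C(t)\qquad\big(t\in\mathcal T,\ \sigma\in\operatorname{Gal}(\overline{\mathbb Q}/K)\big).$$

Choose real numbers $c_1<c_2$ such that the open sets $\{W_C<c_1\}$ and $\{W_C>c_2\}$ are nonempty. Each contains infinitely many points of $\mathcal T$, together with their whole Galois orbits. Let $\overline C$ be the smooth completion of $C$. By (R4), the measure $\mu$ is supported on each of the closed sets
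$$\{W_C\le c_1\}\cup(\overline C\setminus C),\qquad\{W_C\ge c_2\}\cup(\overline C\setminus C).$$
Their intersection is finite, but $\mu$ has no atoms. This contradiction proves Case 2.

### Case 3: $X$ is defined over $\overline{\mathbb Q}$ and has Picard number 20

By the blow-up formula, $I$ is a birational invariant of smooth projective surfaces. For a generically finite surjective morphism $q$, the maps $q^*$ and $q_*$ preserve decomposable classes, and $q_*q^*=\deg q$. So a dominant rational map of surfaces induces an injective pullback on $I$.

By Shioda and Inose [SI], $X$ admits a dominant rational map to the Kummer surface of $A=E\times E$, for some elliptic curve $E/\overline{\mathbb Q}$ with complex multiplication. By specialization, the map may be taken over $\overline{\mathbb Q}$. Pushing forward and pulling back shows that the image of $I(\operatorname{Km}A)$ in $I(A)$ contains $(1+[-1]^*)I(A)$.

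The involution $[-1]$ acts trivially on $NS(A_v)$. By Lemma 5.1, it therefore suffices to show that $\bar\partial_v\neq0$ on $I(A)$ at places above infinitely many primes. We use genus two curves, following Spiess [Sp].

Let $v$ be a place of good reduction above an odd prime $p$ that is inert in the CM field. Then $E_v$ is supersingular, and $\operatorname{End}E_v$ has rank 4. Choose $\varphi\in p\operatorname{End}E_v$ outside $\operatorname{End}(E)\otimes\mathbb Q$. The class of its graph $\Gamma_\varphi$ does not lie in $N_v$. The integer $N=1+\deg\varphi$ is prime to $p$.

The isogeny
$$\Psi:A_v\to A_v,\qquad\Psi(x,y)=(x+\hat\varphi y,\ y-\varphi x)$$
pulls the product polarization back to $N$ times itself. Its kernel is thus a maximal isotropic subgroup of $A_v[N]$. The kernel lifts over $\mathcal O$, since the $N$-torsion is étale. So $\Psi$ lifts to an isogeny $\mathcal A\to\mathcal A'$ onto a principally polarized abelian scheme.

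Let $\mathcal C\subset\mathcal A'$ be a relative theta divisor. Its special fibre $E_1\cup E_2$ is a translate of the union of the two axes, and $\Psi^*[E_1]=[\Gamma_\varphi]$. Thus $[E_1]+[E_2]$ lifts to the generic fibre, but no nonzero multiple of $[E_1]$ does. The geometric generic fibre $C$ therefore cannot be a union of two elliptic curves. It is a smooth curve of genus two, and $\mathcal C$ is normal.

The six Weierstrass points of $C$ differ by 2-torsion points of $\mathcal A'$. As $p$ is odd, their reductions are distinct, and each $E_i$ contains at most four of them. Choose Weierstrass points $P$ and $Q$ with reductions $P_v\notin E_2$ and $Q_v\notin E_1$.

Let $f$ have divisor $2(P)-2(Q)$ on $C$, and put $a_i=\operatorname{ord}_{E_i}f$. Then $a_1\ne a_2$. Otherwise a constant multiple of $f$ would restrict to a function on $E_1$ with divisor $2(P_v)$, which is impossible.

Translation by the 2-torsion point $P-Q$ interchanges $P$ and $Q$. So the sum $\xi$ of $(C,f)$ and its translate is a cycle. Its boundary is a positive multiple of $a_1[E_1]+a_2[E_2]$. Hence $\bar\partial_v\Psi^*\xi$ is a nonzero multiple of $[\Gamma_\varphi]$ modulo $N_v$, and is nonzero. This proves Case 3 and Theorem B. ∎

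**Abelian surfaces.** For any abelian surface $A$, the rational map $A\dashrightarrow\operatorname{Km}A$ induces an injection $I(\operatorname{Km}A)\to I(A)$. It also induces a surjection $H^{1,1}(\operatorname{Km}A,\mathbb R)\to H^{1,1}(A,\mathbb R)$, compatible with the real regulators under Poincaré duality. So Theorems B and C hold for all abelian surfaces as well.
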